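\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}

\newcommand{\BA}{\mathbb A}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[The basic function of a singular variety]{The basic function of a singular variety: growth, theta series, and rational curves}
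\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite-dimensional models of Grinberg, Kazhdan and Drinfeld define a ``basic function'' on the arcs of any variety over a finite field. We first prove that this function always has moderate growth.

Then we show that the rationality observed for spherical varieties fails in general. Every theta series occurs as a generating series of a basic function, local zeta integrals can have a natural boundary, and linear identities between values of basic functions are undecidable. Even for an isolated terminal hypersurface singularity, the basic function need not be motivic.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Subject of the article}
By \cite{GK,Dr}, the arc space of a variety $X$ has a finite-dimensional model at every non-degenerate arc. Bouthier, Ng\^o and Sakellaridis \cite{BNS} used the intersection complexes of these models to define a function $\Phi_X$ on arcs, called the \emph{basic function}. In harmonic analysis it replaces the characteristic function of $X(\mathbb F_q[[t]])$ when $X$ is singular. It has been computed for several classes of spherical varieties, where its generating series is rational and is expressed through local $L$-factors.

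The definition makes sense for every $X$, so one wants to know what kind of function $\Phi_X$ is. Do its zeta integrals converge? Are they rational, like those of Igusa? Is $\Phi_X$ motivic in the sense of \cite{CL1}, so that the transfer principle of \cite{CL2} would carry it to $p$-adic fields?

We show that the first answer is always yes, and that the other two are no. For instance, on the threefold $y^2z+xyz=x^3+wz^3$ the value of $\Phi_X$ at the arc $(w,x,y,z)=(t^2,0,t^N,0)$ is
\[
1+\lfloor\sqrt{N/3}\rfloor .
\]
The reason for both negative answers is that $\Phi_X$ detects rational curves of all degrees in the fibers of a resolution of $X$.

\subsection{Structure of the article}
The results are formulated in \S\ref{s:results}. The growth estimate is proved in \S\ref{s:growth}, where we also recall Drinfeld's models. In \S\ref{s:theta} we compute $\Phi_X$ for cones over powers of the Tate curve. In \S\ref{s:curves} we treat terminal singularities; this section does not depend on \S\ref{s:theta}.

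\section{The basic function}\label{s:results}
\subsection{Conventions}\label{ss:conv}
Let $k$ be a field with $q$ elements and $\ell$ a prime not dividing $q$. A \emph{variety} is a geometrically integral affine $k$-scheme of finite type and positive dimension. An arc $\gamma\in X(k[[t]])$ is \emph{non-degenerate} if its generic point lies in the smooth locus of $X$. For such $\gamma$, the formal neighborhood $\cL(X)_\gamma$ of $\gamma$ in the arc space is isomorphic to $Y_y\times D^\infty$. Here $Y_y$ is the formal neighborhood of a $k$-point of a scheme $Y$ of finite type, and $D$ is the formal disk \cite[\S2]{Dr}.

We write $\IC_Y$ for the direct sum of the intersection complexes of the irreducible components of $Y_{\rm red}$, each normalized to be $\Ql$ in degree $0$ at the generic point. It is pure of weight $0$. By \cite[Proposition~1.2]{BNS} and its proof, the stalk of $\IC_Y$ at $y$ depends only on the formal scheme $Y_y\times D^\infty$. Denote this stalk by $\IC_\gamma$, and let $\Phi_X(\gamma)$ be the trace of Frobenius on it. The same notation is used for arcs over finite extensions $k'$ of $k$. The dimension of a complex of vector spaces means the total dimension of its cohomology.

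\subsection{Formulation of the theorems}
Let $\nu(\gamma)$ be the order along $\gamma$ of the ideal of the singular locus of $X$.

\begin{thm}\label{t:growth}
For every variety $X$ there is a constant $c$ such that
\[
\dim\IC_\gamma\le c^{\nu(\gamma)},\qquad |\Phi_X(\gamma)|\le |k'|^{c\nu(\gamma)}
\]
for all finite extensions $k'$ of $k$, all non-degenerate $\gamma\in X(k'[[t]])$, and all complex embeddings of $\Ql$.
\end{thm}

So if a regular function $f$ vanishes on the singular locus, then $\Phi_X|f|^s$ is bounded for $\mathrm{Re}\,s\gg0$, and its integral against any finite measure converges.

\begin{thm}\label{t:theta}
Let $Q_1,\dots,Q_m$ be positive definite integral quadratic forms on $\BZ^g$. One can explicitly construct an integer $\kappa>0$, a variety $X$ with an action of $\BG_m^m$, and a non-degenerate arc $\gamma_0$ with the following property. For all $N\in\BZ_{\ge0}^m$ the arc $\gamma_N:=t^N\cdot\gamma_0$ satisfies
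\[
\Phi_X(\gamma_N)=\#\{b\in\BZ^g/\{\pm1\}\mid \kappa Q_j(b)\le N_j\text{ for all }j\}.
\]
\end{thm}

For $m=1$ this says that
\[
\sum_N\Phi_X(\gamma_N)T^N=\frac{1+\sum_{b\in\BZ^g}T^{\kappa Q_1(b)}}{2(1-T)}\,.
\]

\begin{ex}\label{ex:threefold}
Let $X\subset\BA^4$ be the hypersurface $y^2z+xyz=x^3+wz^3$, and let $\omega$ be its residue form. We will see in \S\ref{sss:integral} that
\begin{equation}\label{e:zeta}
\int_{\val w=2}\Phi_X\cdot\max(|x|,|y|,|z|)^s\,|\omega|
=\frac{(1-q^{-1})^3}{q^2(1-T)}\sum_{n\ge0}\bigl(T^{3n^2}+T^{3n(n+1)}\bigr),
\end{equation}
where $T=q^{-s}$. The domain of integration is open and closed in $X(k[[t]])$. By Fabry's gap theorem, the line $\mathrm{Re}\,s=0$ is a natural boundary. This holds for every finite field $k$.
\end{ex}

\begin{cor}\label{c:undecidable}
Consider sequences $\varphi(n)=\sum_ia_i\Phi_X(\gamma_{\lambda_i(n)})$, where $X$ and $\gamma_N$ are as in Theorem~\ref{t:theta}, the sum is finite, $a_i\in\BZ$, and the maps $\lambda_i:\BZ_{>0}\to\BZ_{\ge0}^m$ are affine-linear. No algorithm decides whether $\varphi=0$. No algorithm decides whether $\sum\varphi(n)T^n$ is rational.
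\end{cor}

The singularities in Example~\ref{ex:threefold} are not rational. The next theorem deals with much milder ones.

\subsubsection{The setting}\label{sss:setting}
Let $F(z_1,\dots,z_4)$ be a form of degree $d$ defining a smooth surface $S\subset\BP^3$. Number the variables so that $J:=\partial F/\partial z_4$ is nonzero. Fix $m\ge1$ and set
\[
X:=\{u_1v_1+\dots+u_mv_m=F(z)\},\qquad U:=\{y\in\BA^4\mid F(y)=0,\ J(y)\ne0\}.
\]
For $y\in U(k')$ and $N\ge1$, let $b_N(y)$ be the mean value of $\Phi_X$ on the set of arcs
\begin{equation}\label{e:arcs}
v=0,\qquad u\in k'[[t]]^m,\qquad z\in t^Ny+t^{N+1}k'[[t]]^4,\qquad F(z)=0 .
\end{equation}
The mean is taken for the Haar measure in $u,z_1,z_2,z_3$. These coordinates determine $z_4$ by Hensel's lemma.

\begin{thm}\label{t:terminal}
Suppose that $S_{\bar k}$ is not uniruled and contains infinitely many rational curves. Then there are no polynomials $D_0,\dots,D_r\in\BZ[x]$ with $D_0\ne0$, and no $N_0>r$, such that
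\begin{equation}\label{e:recurrence}
\sum_{i=0}^rD_i(|k'|)\,b_{N-i}(y)=0
\end{equation}
for all $N\ge N_0$, all finite extensions $k'$ of $k$, and all $y\in U(k')$.
\end{thm}

\begin{cor}\label{c:motivic}
The basic function of the isolated terminal singularity
\[
uv=z_1^4+z_2^4+z_3^4+z_4^4
\]
is not motivic: no motivic constructible function specializes to it over all finite fields of large characteristic.
\end{cor}

\begin{proof}
Take characteristic $p\equiv1\pmod 4$. The Fermat quartic is an elliptic K3 surface, so it contains infinitely many rational curves \cite[Theorem~1.1]{Tay}. Its Hasse invariant $(p-1)!/(\frac{p-1}4!)^4$ is nonzero, so its $H^2$ is not spanned by algebraic classes. Hence it is not uniruled (cf.\ \cite{Sh}), and Theorem~\ref{t:terminal} applies.

Suppose that $\Phi_X$ is motivic. By \cite[Theorem~14.4.1]{CL1} and the specialization principle of \cite{CL2}, there is a fixed product of factors $1-|k'|^aT^b$, $b>0$, which multiplies each series $\sum b_N(y)T^N$ to a polynomial of bounded degree. This gives a relation \eqref{e:recurrence}.
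\end{proof}

\subsection{Warning}
Theorem~\ref{t:terminal} excludes rationality that is uniform in $k'$ and $y$. We do not know whether a single zeta integral over a fixed field can be irrational when $X$ is terminal. None of our results contradicts the expectations of \cite{BNS} for spherical varieties.

\subsection{Relation to earlier work}
Toric varieties and $L$-monoids are treated in \cite{BNS}, affine closures of $U\backslash G$ in \cite{BFGM}, and a large class of spherical varieties in \cite{SW}. We are not aware of an earlier growth estimate for general $X$, or of an earlier non-motivic example.

The method of \S\ref{s:growth} rests on Beilinson's use of two generic hyperplanes \cite{Be} and on Katz's bounds \cite{Ka}. Related estimates for perverse sheaves are found in \cite{ST,SFFK,WZ}. That rational curves obstruct the lifting of families of arcs is a familiar idea in the Nash problem \cite{IK,LR}. The quadratic terms in \S\ref{s:theta} are an instance of the height jump \cite{BHJ}. The main tool of \S\ref{s:curves} is Braden's theorem \cite{Br}.

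\section{Moderate growth}\label{s:growth}
\subsection{Drinfeld's models}\label{ss:models}
Let $X\subset\BA^{n+l}$ be the scheme of zeros of $f=(f_1,\dots,f_l)$, with coordinates $x\in\BA^n$, $y\in\BA^l$. Let $J$ be the determinant of $\partial f/\partial y$ and $B$ its adjugate matrix. Fix $e\ge1$. Let $M_e$ be the affine scheme whose $R$-points are triples $(h,x,y)$, where $h\in R[t]$ is monic of degree $e$, $x\in(R[t]/h^3)^n$, $y\in(R[t]/h^2)^l$, and
\begin{equation}\label{e:model}
h^2\mid f(x,y),\qquad h^3\mid Bf(x,y),\qquad h\mid J,\qquad J/h\in(R[t]/h)^\times .
\end{equation}
This is the scheme $Z_3$ of \cite[\S3.2]{Dr}. We represent $x$ and $y$ by polynomials of degrees $<3e$ and $<2e$.

Let $\widetilde M_e$ parametrize pairs $(h,\gamma)$, where $\gamma$ is a point of $X$ over the $h$-adic completion of $R[t]$ and $J(\gamma)$ generates the ideal $(h)$. We use two facts from \cite[\S3]{Dr}.

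(a) The scheme $\widetilde M_e$ is isomorphic over $M_e$ to the product of $M_e$ and an infinite-dimensional affine space.

(b) The formal neighborhood of $(t^e,\gamma)$ in $\widetilde M_e$ is $\cL(X)_\gamma$.

So $\IC_\gamma$ is the stalk of $\IC_{M_e}$ at the truncation of $\gamma$, where $e=\val J(\gamma)$.

The proof of (b) is Weierstrass division. Applied at each root of $h$, it identifies the formal neighborhood of any $\bar k$-point $(h,\gamma)$ with the product of the formal neighborhoods of the arcs that $\gamma$ defines at these roots. Together with (a), this gives one more fact.

(c) If $\gamma$ sends every root of $h$ to a smooth point of $X$, then $M_e$ is smooth at the image of $(h,\gamma)$.

\subsection{Deducing Theorem~\ref{t:growth} from Proposition~\ref{p:bound}}
\begin{prop}\label{p:bound}
For each $d$ there is a constant $C_d$ with the following property. If $Z\subset\BA^m$ is defined by $r$ equations of degree $\le d$, then every stalk of $\IC_Z$ has dimension at most $C_d^{m+r}$.
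\end{prop}

Embed the variety $X$ in $\BA^{n+l}$, where $n=\dim X$. We can choose finitely many systems of $l$ equations vanishing on $X$, each with an $l\times l$ Jacobian minor $J_\alpha$, so that the common zero set of the $J_\alpha$ on $X$ is the singular locus. Let $\gamma$ be non-degenerate with $\nu(\gamma)>0$; the case $\nu(\gamma)=0$ is trivial. By the Nullstellensatz there is an $\alpha$ with $e:=\val J_\alpha(\gamma)=O(\nu(\gamma))$.

The scheme defined by the $\alpha$th system coincides with $X$ near the generic point of $\gamma$. So it has the same deformations of $\gamma$, and $\IC_\gamma$ is a stalk of $\IC_{M_e}$ for this system.

Introduce as extra variables the coefficients of the three quotients in \eqref{e:model}, of the inverse $a$ of $J/h$ modulo $h$, and of $(aJ/h-1)/h$. This presents $M_e$ by $O(e)$ equations of bounded degree in $O(e)$ variables. Now Proposition~\ref{p:bound} gives the first inequality of the theorem. The second follows because $H^i(\IC_\gamma)$ has weights $\le i$ and vanishes for $i>\dim M_e=O(e)$.\qed

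\subsection{Proof of Proposition~\ref{p:bound}}
\subsubsection{Generic hyperplanes}
We work with complexes on $P=\BP^m$ over an algebraically closed field, and regard their restrictions to closed subsets as complexes on $P$. For a hyperplane $H$, let $K_{!H}$ and $K_{*H}$ be the $!$- and $*$-extensions of $K|_{P\setminus H}$. Both functors are exact for the perverse t-structure.

We call $H$ \emph{generic} if its coefficients are algebraically independent over a field of definition of the other objects involved; scalars are extended accordingly. The universal hyperplane is smooth over $P$. So for generic $H$ the functor $K\mapsto K|_H[-1]$ is t-exact, and there is a triangle
\begin{equation}\label{e:gysin}
K|_H[-2](-1)\to K\to K_{*H}.
\end{equation}
Applied to $K_{!H_0}$, where $H_0$ is another hyperplane, it shows that $(K_{!H_0})_{*H}$ has zero stalks on $H_0$. Hence
\begin{equation}\label{e:commute}
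(K_{!H_0})_{*H}=(K_{*H})_{!H_0}.
\end{equation}

\subsubsection{An additive measure of complexity}
For generic $H_1,\dots,H_j,H',H''$ put
\[
G_j(K):=\bigl((K|_{H_1\cap\dots\cap H_j}[-j])_{!H'}\bigr)_{*H''},\qquad
\delta_j(K):=\dim R\Gamma(P,G_j(K)),
\]
and let $\delta:=\delta_0+\dots+\delta_m$. Suppose that $K$ is perverse. Then $R\Gamma(P,G_j(K))$ is the cohomology of a perverse sheaf on $P\setminus H''$. By \eqref{e:commute}, it is also the compactly supported cohomology of a perverse sheaf on $P\setminus H'$. So it is concentrated in degree $0$ by Artin's vanishing theorem.

It follows that for any complex $K$ the number $\delta(K)$ is the sum of $\delta(K')$ over the simple constituents $K'$ of its perverse cohomology sheaves, counted with multiplicity. If $K$ is supported at a point, then $\delta(K)$ is the dimension of its stalk.

\begin{lem}\label{l:restriction}
For every hyperplane $H_0$ one has $\delta(K|_{H_0})\le3\delta(K)$.
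\end{lem}

\begin{proof}
We may assume that $K$ is perverse. In view of the triangle $K_{!H_0}\to K\to K|_{H_0}$, it suffices to prove that $\delta_j(K_{!H_0})\le\delta_j(K)+\delta_{j+1}(K)$. For a generic hyperplane $H$ in place of $H_0$ this is an equality, by the exact sequence $0\to K|_H[-1]\to K_{!H}\to K\to0$.

Let $\Omega:=\{(x,H)\in P\times P^\vee\mid x\notin H\}$. The projection $p:\Omega\to P$ is smooth of relative dimension $m$, and $\pi:\Omega\to P^\vee$ is affine. So the complex $R:=\pi_!p^*G_j(K)[m]$ lies in perverse degrees $\ge0$. Hence the sheaf $\mathcal H^{-m}(R)$ has no local sections with nowhere dense support. As $P^\vee$ is smooth, its stalk at $H_0$ is no larger than its generic stalk. By \eqref{e:commute}, these stalks have dimensions $\delta_j(K_{!H_0})$ and $\delta_j(K_{!H})$.
\end{proof}

\subsubsection{End of the proof}
Let $\bar Z\subset P$ be defined by the homogenized equations of $Z$. A point is an intersection of $m$ hyperplanes, so by Lemma~\ref{l:restriction} the stalks of $\IC_{\bar Z}$ have dimension $\le3^m\delta(\IC_{\bar Z})$. Up to shift, each summand of $\IC_{\bar Z}$ is a constituent of the constant sheaf on $\bar Z$. Using \eqref{e:gysin}, we get
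\[
\delta(\IC_{\bar Z})\le\delta\bigl((\Ql)_{\bar Z}\bigr)\le4(\beta_0+\dots+\beta_m),
\]
where $\beta_j$ is the total Betti number of a generic linear section of $\bar Z$ of codimension $j$.

Such a section is a disjoint union of at most $m+1$ sets of the form $\{f_1=\dots=f_r=0\}\subset\BA^a$, with $a\le m$ and $\deg f_i\le d$. The hypersurface $\sum y_if_i=1$ in $\BA^{a+r}$ is a bundle of affine spaces over the complement of such a set. By \cite{Ka}, a hypersurface of degree $\le d+1$ in $\BA^{a+r}$ has total compactly supported Betti number at most $12(d+4)^{a+r+1}$. Thus $\beta_j\le(m+1)\bigl(1+12(d+4)^{m+r+1}\bigr)$.\qed

\section{Theta series}\label{s:theta}
\subsection{The variety $X$}
\subsubsection{The construction}\label{sss:construction}
For a large integer $c$ the forms $cQ_j(b)-\sum b_\mu^2$ are positive definite, hence sums of squares of rational linear forms. Clearing denominators, we get an integer $\kappa>0$, integral linear forms $\ell_1,\dots,\ell_r$ on $\BZ^g$, and a partition $\{1,\dots,r\}=I_1\sqcup\dots\sqcup I_m$ such that
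\[
\kappa Q_j=3\sum_{i\in I_j}\ell_i^2
\]
and the coordinate forms occur among the $\ell_i$.

Let $E\subset\BP^2\times\BA^1$ be the family $y^2z+xyz=x^3+wz^3$. Over the locus $w(1+432w)\ne0$ it is an elliptic curve. Let $A$ be its $g$th fiber power over this locus. Each $\ell_i$ defines a homomorphism $A\to E$. The line bundle $\bigotimes_{i\in I_j}\ell_i^*\cO(-1)$ is a subbundle of the trivial bundle with fiber $V_j:=(k^3)^{\otimes I_j}$.

Let $X^\circ\to A$ be the $\BG_m^m$-torsor of tuples $(\xi_1,\dots,\xi_m)$ of nonzero vectors in these line bundles. It is a smooth locally closed subvariety of $\BA^1\times\prod V_j$. We define $X$ to be its closure, and $\gamma_0$ to be the arc
\[
w=t^2,\qquad \xi_j=(0,1,0)^{\otimes I_j}.
\]
For $g=r=m=1$ we get the threefold of Example~\ref{ex:threefold}.

\subsubsection{The Tate curve}\label{sss:tate}
We recall some facts from \cite{Ta} and \cite[Ch.~VII]{DR}. Over $k[[w]]$ the curve $E$ is the Tate curve, and its parameter $\tau$ is a uniformizer. Put
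\[
\mu_n:=u^{3n}\tau^{3\binom n2},\qquad \theta_i(u):=\sum_{n\in\BZ}(-1)^n\mu_n\,(u\tau^n)^i,\quad i=0,1,2 .
\]
There is a vector $\vartheta(u)$, obtained from $(\theta_0,\theta_1,\theta_2)$ by a matrix in $GL_3(k[[\tau]])$, with the following property. For every complete valued field $K$ over $k[[\tau]]$ with $0<|\tau|<1$, the map $u\mapsto[\vartheta(u)]$ is an isomorphism of analytic groups $K^\times/\tau^\BZ\to E(K)$.

Let $\widetilde E$ be the $\tau$-adic formal scheme glued from the charts with coordinates $u\tau^n$ and $u^{-1}\tau^{1-n}$, $n\in\BZ$. On the $n$th chart the vector $\vartheta/\mu_n$ is regular and nowhere zero. The resulting map from $\widetilde E$ to the completion of $E$ along $w=0$ is an etale $\BZ$-torsor. The description of $\vartheta$ on the charts shows that the least valuation of a coordinate of $\vartheta(u)$ is
\begin{equation}\label{e:norm}
\val\vartheta(u)=3\min_n\Bigl(n\val u+\tbinom n2\val\tau\Bigr).
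\end{equation}

\subsubsection{The cone}
Let $\BT$ be the torus with coordinates $\tau$, $u=(u_1,\dots,u_g)$ and $c=(c_1,\dots,c_m)$. The formulas
\begin{equation}\label{e:Psi}
w=w(\tau),\qquad \xi_j=c_j\bigotimes_{i\in I_j}\vartheta(u^{\ell_i})
\end{equation}
define a surjective local isomorphism $\Psi$ from the part $|\tau|<1$ of $\BT(K)$ to the part $|w|<1$ of $X^\circ(K)$.

Let $C$ be the set of all $(a,b,N)\in\BR\times\BR^g\times\BR^m$ such that $a\ge0$ and
\[
N_j+3\sum_{i\in I_j}\Bigl(n_i\ell_i(b)+\tbinom{n_i}2a\Bigr)\ge0\quad\text{for all $j$ and all $n_i\in\BZ$}.
\]
This is a closed convex cone. Its part with $a=0$ is given by $b=0$, $N\ge0$, so it contains no line. By \eqref{e:norm}, the point $\Psi(\gamma')$ is integral if and only if $\val\gamma'\in C$.

A nonzero lattice point of $C$ is \emph{indecomposable} if it is not a sum of two such points. Let $p(v)$ be the number of ways to write $v$ as an unordered sum of indecomposable points.

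\begin{prop}\label{p:partition}
Let $\gamma'\in\BT(k((t)))$ have valuation $v=(a,b,N)\in C$ with $a>0$. Then $\Phi_X(\Psi(\gamma'))=p(v)$.
\end{prop}

For the toric variety of a finitely generated cone, the same formula is \cite[Theorem~3.1]{BNS}. \emph{The idea is that the arcs of $X$ behave like the arcs of a toric variety whose cone has infinitely many rays.}

\subsection{Deducing Theorem~\ref{t:theta} from Proposition~\ref{p:partition}}
\subsubsection{Counting partitions}
The indecomposable points with $a=0$ are the basis vectors of $\BZ^m$. Those with $a=1$ are
\[
(1,b,\eta(b)),\qquad b\in\BZ^g,\qquad \eta_j(b):=3\sum_{i\in I_j}\binom{\ell_i(b)}2 .
\]
The arc $\gamma_N$ corresponds to $v=(2,0,N)$. No point $(2,0,N')$ is indecomposable. So a partition of $v$ consists of $(1,b,\eta(b))$, $(1,-b,\eta(-b))$, and a uniquely determined collection of basis vectors. It exists if and only if $\eta(b)+\eta(-b)\le N$. Finally, $\eta_j(b)+\eta_j(-b)=\kappa Q_j(b)$.\qed

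\subsubsection{Proof of \eqref{e:zeta}}\label{sss:integral}
Up to a unit of $k[[\tau]]$, the form $\omega$ is $d\tau\wedge\frac{du}u\wedge\frac{dc}c$. The non-degenerate arcs with $\val w=2$ correspond bijectively to the points of $\BT(k((t)))$ with valuation $(2,0,N)$ or $(2,1,N)$, where $N\ge0$ is the valuation of $(x,y,z)$. The points with a given valuation have volume $q^{-2}(1-q^{-1})^3$.

We know that $p(2,0,N)=\#\{n\ge0\mid3n^2\le N\}$. The same count with $b=n+1$ and $b=-n$ gives $p(2,1,N)=\#\{n\ge0\mid3n(n+1)\le N\}$. It remains to sum over $N$.\qed

\subsubsection{Proof of Corollary~\ref{c:undecidable}}
By the negative solution of Hilbert's tenth problem, no algorithm decides whether a system $F_1(b')=\dots=F_{m-2}(b')=0$ of degree $\le2$ has an integer solution. Homogenize $F_j$ to a quadratic form $\widetilde F_j(b_0,b')$, add one more variable $b''$, and put $b=(b_0,b',b'')$. For a large integer $c$ the forms
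\[
Q_1=c|b|^2,\qquad Q_2=Q_1+b_0^2,\qquad Q_{j+2}=Q_1+\widetilde F_j
\]
are positive definite. Put $\lambda(n):=\kappa\cdot(n,n+1,n,\dots,n)$ and
\[
\varphi(n):=\sum_{\varepsilon\in\{0,1\}^m}(-1)^{\varepsilon_1+\dots+\varepsilon_m}\,\Phi_X(\gamma_{\lambda(n)-\varepsilon}).
\]
By Theorem~\ref{t:theta}, $\varphi(n)$ counts the $b$ with $Q_1(b)=n$, $b_0=1$ and $F(b')=0$. So
\[
\sum_n\varphi(n)T^n=T^c\cdot\sum_{b''\in\BZ}T^{cb''^2}\cdot\sum_{F(b')=0}T^{c|b'|^2}.
\]
This series is zero if and only if the system has no solution. As $T^c$ tends to $-1$ radially, the first sum on the right decreases faster than any power of $1-|T|$, while the second grows at most like a power of $(1-|T|)^{-1}$. So the series is rational only if it is zero.\qed

\subsection{Proof of Proposition~\ref{p:partition}}
Put $\Lambda:=\bar k[[s,t]]$. A \emph{wedge at an arc $\gamma$} is a $\Lambda$-point of the variety which equals $\gamma$ modulo $s$.

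\begin{lem}\label{l:comparison}
Let $\gamma',\gamma$ be non-degenerate arcs in varieties $X',X$. Let $\Psi$ be a morphism from the formal neighborhood of $\gamma'(0)$ to that of $\gamma(0)$, taking $\gamma'$ to $\gamma$. Suppose that $\Psi$ is injective on first-order deformations of $\gamma'$, and that every wedge at $\gamma$ is the image of a wedge at $\gamma'$. Then $\Phi_X(\gamma)=\Phi_{X'}(\gamma')$.
\end{lem}

\begin{proof}
Write $\cL(X)_\gamma=Y_y\times D^\infty$. Its ring of functions $R$ is the completion of $\cO_{Y,y}[x_1,x_2,\dots]$ at the origin. Wedges at $\gamma$ are the same as continuous $k$-homomorphisms $R\to\bar k[[s]]$. Let $I\subset R$ be the intersection of their kernels.

An element of $R$ is a series $\sum c_\alpha x^\alpha$ with $c_\alpha\in\widehat\cO_{Y,y}$. It lies in $I$ if and only if every $c_\alpha$ is nilpotent. To see the ``only if'' part, set almost all $x_i$ equal to zero, and recall that an element of $\widehat\cO_{Y,y}[[x_1,\dots,x_n]]$ vanishing at all $\bar k[[s]]$-points is nilpotent. Thus $R/I$ is the ring of functions on $(Y_{\rm red})_y\times D^\infty$.

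Define $R'$ and $I'$ in the same way. By the first assumption, $R\to R'$ is surjective on cotangent spaces. So it is surjective on associated graded rings, and hence surjective and open. By the second assumption, $I$ is the preimage of $I'$. Therefore $R/I\simeq R'/I'$ as topological rings, and we conclude by \S\ref{ss:conv}.
\end{proof}

\begin{lem}\label{l:tree}
Make $\Lambda$ a $k[[\tau]]$-algebra by sending $\tau$ to a nonzero non-unit. Then every $P\in E(\Frac\Lambda)$ equals $[\vartheta(u)]$ for some $u\in\Lambda[\tau^{-1}]^\times$. The coordinates of $\vartheta(u)$ generate the unit ideal of $\Lambda[\tau^{-1}]$.
\end{lem}

\begin{proof}
After a sequence of blow-ups of closed points $\Sigma\to\Spec\Lambda$, the point $P$ becomes a morphism $\Sigma\to E$. The closed fiber of $\Sigma$ is a tree of projective lines or a point, so every etale $\BZ$-torsor on it is trivial. Hence $P$ lifts to a map $\widehat\Sigma\to\widetilde E$, where $\widehat\Sigma$ is the completion along the closed fiber.

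The image lies in finitely many charts. So for large $n$ the functions $\tau^nu^{\pm1}$ and $\tau^n\vartheta$ are regular on $\widehat\Sigma$. By the theorem on formal functions, $\tau^nu^{\pm1}\in\Lambda$, and $\tau^n\vartheta(u)$ is a section of $P^*\cO(-1)\subset\cO_\Sigma^3$. At each closed point of $\Sigma$ this section is a generator times a divisor of a power of $\tau$, by \S\ref{sss:tate}. So it vanishes only where $\tau$ does.
\end{proof}

\subsubsection{Reduction to a toric variety}
Since $C$ is closed and contains no line, $C\cap(v-C)$ has finitely many lattice points. Let $\sigma\subset C$ be the cone they generate, and let $X_\sigma\supset\BT$ be its affine toric variety. Then $\gamma'$ is an arc in $X_\sigma$. The partitions of $v$ into indecomposables are the same for $\sigma$ and for $C$. So $\Phi_{X_\sigma}(\gamma')=p(v)$ by \cite[Theorem~3.1]{BNS}.

The exponent of $\mu_n(u\tau^n)^i$, $0\le i\le2$, lies on the segment joining those of $\mu_n$ and $\mu_{n+1}$. So every monomial in \eqref{e:Psi} is regular on $X_\sigma$. As $\sigma$ is finitely generated, the series converge $\tau$-adically on $X_\sigma$. They satisfy the equations of $X$, since their values over complete fields do. Thus $\Psi$ maps the completion of $X_\sigma$ along $\tau=0$ to $X$.

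This map is injective on first-order deformations of $\gamma'$, because it is a local isomorphism over $k((t))$. By Lemma~\ref{l:comparison}, it remains to lift wedges.

\subsubsection{Lifting a wedge}
A wedge at $\Psi(\gamma')$ gives an element $\tau\in\Lambda$ prime to $s$, a point $P\in A(\Lambda_{(s)})$, and vectors $\xi_j\in V_j\otimes\Lambda$. By Lemma~\ref{l:tree}, $\ell_i(P)=[\vartheta(u^{(i)})]$ with $u^{(i)}\in\Lambda[\tau^{-1}]^\times$. Multiplying by a power of $\tau$, we arrange that $u^{(i)}\equiv u^{\ell_i}(\gamma')$ modulo $s$.

Let $u=(u_1,\dots,u_g)$ consist of the $u^{(i)}$ attached to the coordinate forms. Apply Tate's theorem over the completion of $\Frac\Lambda$ at a prime divisor of $\tau$. It shows that $u^{(i)}/u^{\ell_i}$ is a power of $\tau$. Reducing modulo $s$, we see that $u^{(i)}=u^{\ell_i}$. So \eqref{e:Psi} holds for unique elements $c_j$, and the last assertion of Lemma~\ref{l:tree} shows that $c_j\in\Lambda[\tau^{-1}]$.

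We have obtained a point $\psi=(\tau,u,c)\in\BT(\Lambda_{(s)})$ equal to $\gamma'$ modulo $s$. For a height one prime $\mathfrak p\ne(s)$ of $\Lambda$, let $v_{\mathfrak p}$ be the valuation of $\psi$ at $\mathfrak p$. Then $v_{\mathfrak p}\in C$. Indeed, for $\tau\in\mathfrak p$ this follows from \eqref{e:norm} and the integrality of the $\xi_j$. For $\tau\notin\mathfrak p$ one has $v_{\mathfrak p}=(0,0,N')$ with $N'\ge0$.

Factor the coordinates of $\psi$ into primes and set $s=0$. This gives $v=\sum m_{\mathfrak p}v_{\mathfrak p}$, where $m_{\mathfrak p}\ge1$ is the intersection multiplicity of $\mathfrak p$ and $(s)$. So $v_{\mathfrak p}\in C\cap(v-C)$, and therefore $v_{\mathfrak p}\in\sigma$. Since $\Lambda$ is normal, $\psi\in X_\sigma(\Lambda)$. This is the required lift.\qed

\section{Rational curves and terminal singularities}\label{s:curves}
We keep the notation of \S\ref{sss:setting} and the assumptions of Theorem~\ref{t:terminal}. For a curve $\Gamma\subset S_{\bar k}$ not contained in $\{J=0\}$, let $U_\Gamma\subset U_{\bar k}$ be its preimage. This is an irreducible surface in the threefold $U_{\bar k}$.

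\subsection{Deducing Theorem~\ref{t:terminal} from Proposition~\ref{p:curves}}
\begin{prop}\label{p:curves}
(i) The function $b_N$ is the trace function of a pure complex $K_N$ on $U$.

(ii) If $\Gamma\not\subset\{J=0\}$ is a rational curve of degree $N$, then $U_\Gamma$ is the support of a simple perverse constituent of $(K_N)_{\bar k}$.
\end{prop}

The Grothendieck group of $\Ql$-complexes on $U$ has the simple perverse sheaves as a basis. Its elements are determined by their trace functions over all $k'$ \cite[Th\'eor\`eme~1.1.2]{La}. Multiplication of functions by $|k'|$ corresponds to the Tate twist, which permutes the basis freely and preserves supports. So this group is a direct sum of torsion-free $\BZ[x^{\pm1}]$-modules indexed by supports.

Since $K_N$ is pure, its different perverse cohomology sheaves have different weights. So no constituent cancels in the class $[K_N]$. By (ii), infinitely many supports occur in these classes. Choose one which does not occur for $N<N_0$, and take the least $N$ for which it does. A relation \eqref{e:recurrence} would say that $D_0$ annihilates the corresponding component of $[K_N]$. This is impossible.\qed

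\subsection{Proof of Proposition~\ref{p:curves}(i)}
\subsubsection{Hyperbolic localization}
Let $\BG_m$ act on an affine $k$-scheme $Z$ of finite type. Let $Z^+$ and $Z^-$ be the closed sets of points having a limit as $\lambda\to0$ and as $\lambda\to\infty$. Let $\pi^\pm$ be the limit maps to the fixed locus, and put $L^\pm(K):=\pi^\pm_!(K|_{Z^\pm})$.

Apply \cite[Theorems~1 and~8]{Br} to an equivariant closed embedding of $Z$ into a vector space. We get that on equivariant complexes the functors $L^\pm$ preserve purity and are interchanged by Verdier duality.

\subsubsection{The first localization}
Put $e:=(d-1)N$. Let $M$ be the model $M_e$ of \S\ref{ss:models} for $X$, with $z_4$ in the role of $y$. Let $M'$ be the same model for the cone $\{F=0\}\subset\BA^4$.

Let $\BG_m$ act on $M$ by $(u,v)\mapsto(\lambda u,\lambda^{-1}v)$. The fixed locus is $M'$, and $M^+=\{v=0\}=M'\times\BA^{3em}$. So $G:=L^+(\IC_M)$ is a pure complex on $M'$.

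\subsubsection{The second localization}
Consider the commuting action
\[
(h,z,u,v)\mapsto\bigl(\lambda^eh(t/\lambda),\ \lambda^Nz(t/\lambda),\ u(t/\lambda),\ \lambda^{dN}v(t/\lambda)\bigr).
\]
The complex $G$ is equivariant for it. From now on $L^\pm$ and $\pi^\pm$ refer to this action on $M'$.

Note that $N<2e$ and $dN<3e$. So the fixed points in $M'$ are the points $h=t^e$, $z=t^Ny$ with $y\in U$. We identify the fixed locus with $U$.

The fiber of $\pi^-$ over $y$ is given by $h=t^e$ and $z\equiv t^Ny\bmod t^{N+1}$. On it, \eqref{e:model} says that $F(z/t^N)\equiv0\bmod t^{2e-N}$. By Hensel's lemma, this determines $z_4$ modulo $t^{2e}$. So the fiber is an affine space, whose coordinates are the remaining coefficients of $z_1,z_2,z_3$. Its preimage in $M^+$ consists exactly of the truncations of the arcs \eqref{e:arcs}.

By \S\ref{ss:models} and the trace formula, $b_N$ is the trace function of a Tate twist $K_N$ of $L^-(G)$. This complex is pure.\qed

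\subsection{Proof of Proposition~\ref{p:curves}(ii)}
\subsubsection{A direct summand}
Let $V\subset M'$ be the invariant open set where the vector $z$ does not vanish at any root of $h$. Since $S$ is smooth, \S\ref{ss:models}(c) shows that $V$ is smooth and that $M$ is smooth along $V\times\BA^{3em}$. So $G|_V$ is a shifted and twisted constant sheaf.

A pure complex is geometrically a direct sum of shifted simple perverse sheaves \cite[5.3.8, 5.4.5]{BBD}. Hence, over $\bar k$, a shift of $I:=\IC_{\overline V}$ is a direct summand of $G$. Therefore a shift of $L^-(I)$ is a direct summand of $K_N$ over $\bar k$.

Let $\Sigma_N\subset U_{\bar k}$ be the closed support of $L^-(I)$. We will show that $\dim\Sigma_N\le2$ and $\Sigma_N\supset U_\Gamma$. Then $U_\Gamma$ is an irreducible component of $\Sigma_N$, so it is the support of a simple constituent.

\subsubsection{The support has dimension at most $2$}
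Since $\overline V$ is closed and invariant, $\Sigma_N\subset U\cap\overline V$. Let $y\in(U\cap\overline V)(\bar k)$. Choose a $\bar k[[s]]$-point of $M'$ with closed point $y$ and generic point in $V$. Lift it using \S\ref{ss:models}(a). We get $z\in\bar k[[s,t]]^4$ such that
\[
F(z)=0,\qquad (J(z))=(h),\qquad z(0,t)=t^Ny+\cdots .
\]
A common prime factor of the $z_i$ would divide $J(z)$, and hence $h$. The definition of $V$ excludes this.

Blow up closed points until the ideal $(z_1,\dots,z_4)$ becomes invertible, say $\cO(-D)$. The divisor $D$ is exceptional, and $z$ defines a morphism $\phi$ to $S$ with $\phi^*\cO(1)=\cO(-D)$. Write the divisor of $s$ as $C_0+\sum m_iE_i$, where $C_0$ is the strict transform and the $E_i$ are the exceptional lines, so that $m_i\ge1$. Intersecting with $D$ gives
\[
\sum m_i\deg\bigl(\phi^*\cO(1)|_{E_i}\bigr)=D\cdot C_0=N .
\]
So the connected set $\phi(\bigcup E_i)$ is a union of rational curves of degree $\le N$. It contains $[y]$. As $S_{\bar k}$ is not uniruled, it has only finitely many such curves. Thus $\dim\Sigma_N\le2$.

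\subsubsection{The support contains $U_\Gamma$}
Each summand of $I$ is self-dual up to shift and twist. So $\Sigma_N$ is also the closed support of $L^+(I)$.

Let $y\in U_\Gamma(\bar k)$. Parametrize $\Gamma$ birationally by $\BP^1$ so that $\infty\mapsto[y]$. This gives a vector $z\in\bar k[t]^4$ without zeros, of degree $N$, with leading coefficient $y$ and with $F(z)=0$. The polynomial $h:=J(z)/J(y)$ is monic of degree $e$. So $(h,z)$ is a point of $V$, and it tends to $y$ as $\lambda\to0$.

Let $Z$ be the fiber of $\pi^+$ over $y$. We have shown that its open subset $Z\cap V$ is nonempty; let $a$ be its dimension. Consider the exact sequence
\[
H_c^{2a-1}(Z\setminus V,I)\to H_c^{2a}(Z\cap V,\Ql)\to H_c^{2a}(Z,I).
\]
Everything is defined over a finite field. The first term has weights $\le2a-1$, while the second is nonzero and pure of weight $2a$. So the third term is nonzero. It is a cohomology group of the stalk of $L^+(I)$ at $y$. Therefore $y\in\Sigma_N$.\qed

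\end{document}
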